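\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{BVconj}{Bergeron--Venkatesh conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\detp}{{\det}'}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title[Torsion growth in dimension five]{The upper bound for torsion growth in five-dimensional locally symmetric spaces of higher rank}
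\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold modelled on $\SL_3(\R)/\SO(3)$ or on $\HH^2\times\HH^3$. We prove the upper bound in the Bergeron--Venkatesh conjecture for $M$, for all coefficients including $\Z$: the growth rate of torsion in the second homology of finite covers converging to the universal cover is at most the $L^2$-torsion of $M$. For $\SL_3(\R)$ and integer coefficients, the bound holds uniformly over all lattices with injectivity radius bounded below.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite center and no compact factors, let $X=G/K$ be its symmetric space, and let $r$ be its real rank. All lattices $\Gamma<G$ in this paper are cocompact and torsion-free, so $M=\Gamma\backslash X$ is a closed orientable aspherical manifold. A \emph{coefficient module} is a $\Z\Gamma$-module $L$ which is free of finite rank over $\Z$.

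A sequence $M_n=\Gamma_n\backslash X$ \emph{converges to $X$} (in the sense of Benjamini and Schramm) if, for every fixed $R$, the points of injectivity radius at most $R$ have volume $o(\vol M_n)$. If moreover the $\Gamma_n$ are finite-index subgroups of one lattice $\Gamma$, they form a \emph{Farber sequence}. A nested sequence of normal subgroups with trivial intersection is an example. For $G=\SL_3(\R)$, convergence to $X$ is automatic as soon as $\vol M_n\to\infty$ \cite[Theorem 1.5]{7s}.

A smooth triangulation of $M$ makes $C_*(X)\otimes L$, with the diagonal action, into a finite complex of based free $\Z\Gamma$-modules. Write $F_j$ for the logarithm of the Fuglede--Kadison determinant of its $j$th boundary map. The \emph{$L^2$-torsion} is
$$\rho^{(2)}(M;L)=\sum_j(-1)^{j+1}F_j .$$
See \cite{LuckBook} for background.

\medskip

The central problem about torsion in the homology of $M_n$ is the following \cite[Conjecture 1.3]{BV}. L\"uck made a parallel conjecture for aspherical manifolds \cite[Conjecture 1.12]{Luck13}.

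\begin{BVconj}
Let $\Gamma$ be a cocompact congruence lattice, $L$ an arithmetic $\Gamma$-module, and $\Gamma_n$ a decreasing sequence of congruence subgroups with trivial intersection. Then
$$\lim_{n\to\infty}\frac{\log|H_j(\Gamma_n;L)_{\tors}|}{[\Gamma:\Gamma_n]}$$
exists. It is zero unless $G$ has fundamental rank one and $j=(\dim X-1)/2$. In that case it equals $c_{G,L}\vol M$, for an explicit constant $c_{G,L}>0$.
\end{BVconj}

Up to the sign $(-1)^{(\dim X-1)/2}$, the number $c_{G,L}\vol M$ is the analytic $L^2$-torsion \cite[\S5]{BV}. This agrees with $\rho^{(2)}(M;L)$ by the $L^2$ Cheeger--M\"uller theorem for unimodular bundles; see \cite{Zhang} and \cite[Theorem 1.2]{Wass}.

For hyperbolic $3$-manifolds and $L=\Z$, L\^e proved that the upper limit is at most the predicted value $\vol M/6\pi$ \cite{Le}. In higher rank, exponential growth is first predicted in dimension five, for the two spaces
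$$\SL_3(\R)/\SO(3)\qquad\text{and}\qquad\HH^2\times\HH^3,$$
and it should occur in $H_2$.

Bergeron and Venkatesh computed the limit of the alternating sum over $j$ when $L$ is \emph{strongly acyclic}, meaning that all the Hodge Laplacians of all the $M_n$ have a common spectral gap. This excludes $L=\Z$. One might hope that their argument still gives an inequality when there is no gap, but two things go wrong. The first is that rational homology contributes regulators, which could be exponentially large. The second is that normalized determinants are only upper semicontinuous, and half of them enter with a minus sign. For general matrices over group rings they can really fail to converge, as Kammeyer recently showed \cite{Kam}.

\medskip

A different line of work shows that torsion is small in low degrees. Ab\'ert, Gelander and Nikolov treated $H_1$ of right-angled lattices \cite{AGN}. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau treated non-uniform arithmetic lattices below the rational rank \cite{ABFG}. Building on work of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}, Slutsky proved that $\log|H_1(M_n;\Z)_{\tors}|=o(\vol M_n)$ for all irreducible higher-rank manifolds converging to $X$ \cite{Sl}. These are vanishing theorems, and they do not apply in the degree where growth is expected. There, for cocompact lattices of higher rank and $L=\Z$, the only upper bound we know of is the linear one from Gabber's lemma \cite{Soule}, whose constant depends on a triangulation.

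We prove the upper bound with the conjectured constant, for both five-dimensional spaces.

\begin{theorem}\label{thm:covers}
Let $X$ be $\SL_3(\R)/\SO(3)$ or $\HH^2\times\HH^3$, let $M=\Gamma\backslash X$, and let $L$ be any coefficient module. For every Farber sequence $\Gamma_n\le\Gamma$,
$$\limsup_{n\to\infty}\frac{\log|H_2(\Gamma_n;L)_{\tors}|}{[\Gamma:\Gamma_n]}\le\rho^{(2)}(M;L).$$
In every other degree the corresponding limit is zero.
\end{theorem}

For $\SL_3(\R)$ the lattices do not have to be commensurable.

\begin{theorem}\label{thm:uniform}
Let $G=\SL_3(\R)$ and $\delta,\varepsilon>0$. If $M=\Gamma\backslash X$ has injectivity radius at least $\delta$, and $\vol M$ is sufficiently large in terms of $\delta$ and $\varepsilon$, then
$$\log|H_2(M;\Z)_{\tors}|\le(c_{G,\Z}+\varepsilon)\vol M.$$
\end{theorem}

\begin{remark}
We do not prove the matching lower bound, which remains open for $L=\Z$. The bound in Theorem \ref{thm:covers} is attained for strongly acyclic $L$ along normal congruence towers, because the second assertion of the theorem reduces the alternating sum in \cite[(1.4.2)]{BV} to one term. For $L=\Z$ and irreducible $\Gamma$, that second assertion already follows from Slutsky's theorem and Poincar\'e duality.
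\end{remark}

Both theorems rest on an approximate chain contraction, which exists for every $G$ of higher rank. We construct it in two settings. In each, $M_n$ converges to $X$, and $\Gamma_n$ acts freely on a contractible cell complex $Y_n$ whose vertices are points of $X$.
\begin{enumerate}
\item[(A)] The $\Gamma_n$ form a Farber sequence in $\Gamma$, the module $L$ is arbitrary, and $Y_n$ is $X$ with the lift of a fixed regular cell decomposition of $M$.
\item[(B)] The $M_n$ have injectivity radius at least $\delta>0$, and $L=\Z$. The vertex set of $Y_n$ is the preimage of a maximal $(\delta/10)$-separated subset of $M_n$, and $Y_n$ is the nerve of the open $(\delta/10)$-balls about these points.
\end{enumerate}
The complex $\cC=(C_*(Y_n)\otimes L)_{\Gamma_n}$ computes $H_*(\Gamma_n;L)$. In (B) its basis is given by the orbits of cells. In (A) its basis consists of the elements $ge\otimes g\ell$, where $e$ runs over representatives of the $\Gamma$-orbits of cells, $\ell$ over a basis of $L$, and $g$ over $\Gamma_n\backslash\Gamma$. We declare these bases orthonormal. The boundary maps then have norm bounded independently of $n$. Throughout, $v_n=\vol M_n$, and $C$ and $c$ denote positive constants which do not depend on $n$ or on the parameter $t$ below.

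\begin{theorem}\label{thm:contraction}
Suppose $r\ge2$, in setting {\rm(A)} or {\rm(B)}. For every sufficiently large $t$ and all $n\ge n_0(t)$, there are integer matrices $h_0:\cC_0\to\cC_1$ and $h_1:\cC_1\to\cC_2$, of operator norm at most $e^{Ct}$, such that
$$\rank(1-\partial h_0)\le t^{-6/5}v_n\qquad\text{and}\qquad\rank(1-\partial h_1-h_0\partial)\le t^{-6/5}v_n.$$
\end{theorem}

\begin{remark}
What matters is that $6/5>1$, so that the rank times the logarithm of the norm is small compared with $v_n$. This trade-off is the one behind the cheap rebuilding of \cite{AGN,ABFG}. Our construction starts from Slutsky's idea of covering $M_n$ by large balls with sparse random centers and patching the points that are missed \cite{Sl}. In rank two his estimate gives the exponent $1/2$. We raise it above $1$ by changing the metric and adding a second round of sampling. The plan of neutralizing the determinants of the wrong sign comes from L\^e's work in dimension three \cite{Le}.
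\end{remark}

\section{Proof}

We begin by deducing Theorems \ref{thm:covers} and \ref{thm:uniform} from Theorem \ref{thm:contraction}. The extra ingredient is a lemma about integer matrices, which shows that an approximate contraction controls regulators and small singular values as well as torsion.

For a discrete subgroup $\Lambda$ of a Euclidean space, let $\vol\Lambda$ be its covolume in its real span. Every subgroup of $\Z^m$ has $\vol\Lambda\ge1$. Write $\detp f$ for the product of the nonzero singular values of a linear map $f$. If $\Lambda\le\Z^m$ and $\ker f$ is defined over $\Q$, then
\begin{equation}\label{eq:covol}
\vol(\Lambda\cap\ker f)\,\vol f(\Lambda)=\vol(\Lambda)\,\detp(f|_{\Lambda\otimes\R});
\end{equation}
see \cite[\S2.1]{BV}. Let $A$ be an integer matrix, and let $\overline{\im}\,A$ be the group of integer points in its real image. Taking $\Lambda=\Z^m$ gives
\begin{equation}\label{eq:gabber}
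\detp A=\vol(\ker A)\,\vol(\overline{\im}\,A)\,|(\operatorname{coker}A)_{\tors}|.
\end{equation}
So $\detp A$ and each factor on the right lie between $1$ and $\|A\|^{\rank A}$. For the last factor, this is a form of Gabber's Hadamard-type bound \cite[Proposition 3]{Soule}; see also \cite[Lemma 3]{HKP}.

Now let $\cC$ be a finite complex of based free abelian groups. Let $Z_j$ be its group of $j$-cycles, $\beta_j$ its $j$th Betti number, and $T_j$ the torsion subgroup of $H_j(\cC)$. The \emph{regulator} $R_j$ is the covolume of the orthogonal projection of $Z_j$ to the harmonic space $\mathcal H_j=\ker\partial_j\cap\ker\partial_{j+1}^{\top}\subset\cC_j\otimes\R$. By the universal coefficient theorem, the integer cocycles project onto the dual lattice in $\mathcal H_j$, which has covolume $1/R_j$.

\begin{lemma}\label{lem:algebra}
Let $b\ge2$. Suppose that $h:\cC_j\to\cC_{j+1}$ and $h':\cC_{j-1}\to\cC_j$ are integer matrices, that $h,h',\partial_j,\partial_{j+1}$ have norm at most $b$, and that
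$$P=1-\partial_{j+1}h-h'\partial_j$$
has rank at most $k$. Then:
\begin{enumerate}
\item $\beta_j\le k$ and $|T_j|\le b^{4k}$;
\item $R_j\ge b^{-5k}$;
\item $R_{j+1}\le b^{4k+3\beta_{j+1}}$;
\item the product of the singular values of $\partial_{j+1}$ lying in $(0,1/b)$ is at least $b^{-13k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\partial=\partial_{j+1}$, and put
$$Q=1-h\partial,\qquad A=P\partial=\partial Q.$$
Then $\|Q\|\le b^3$, both $\|P\|$ and $\|A\|$ are at most $b^4$, and $\rank A\le k$. Every $j$-cycle $z$ satisfies
\begin{equation}\label{eq:cycle}
z=\partial hz+Pz.
\end{equation}

(1) The map $z\mapsto Pz$ induces a homomorphism $H_j(\cC)\to P\cC_j/A\cC_{j+1}$. It is injective: if $Pz=Ay=\partial Qy$, then $z$ is a boundary by \eqref{eq:cycle}. The target has rank at most $k$ and is a subgroup of $\operatorname{coker}A$. Now apply \eqref{eq:gabber} to $A$.

(2) The group $U=\overline{\im}\,P^{\top}$ has rank at most $k$, and $\vol U\le b^{4k}$ by \eqref{eq:gabber}. By \eqref{eq:covol} with $f=\partial^{\top}$, the subgroup $U_0$ of cocycles in $U$ has $\vol U_0\le b^{5k}$. If $z$ is an integer cocycle, then $P^{\top}z=z-\partial_j^{\top}h'^{\top}z$ is a cohomologous cocycle lying in $U_0$. So $U_0$ projects onto the lattice of covolume $1/R_j$ in $\mathcal H_j$. Applying \eqref{eq:covol} to this projection gives $1/R_j\le\vol U_0$.

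(3) Let $\Lambda\le\cC_{j+1}$ be the kernel of $A$. Then $\vol\Lambda\le b^{4k}$ by \eqref{eq:gabber}. Since $\partial Q=A$, we have $Q\Lambda\subset Z_{j+1}$. Since $Z_{j+1}\subset\Lambda$ and $Q$ is the identity on $Z_{j+1}$, this inclusion is an equality. Let $f$ be $Q$ followed by the projection to $\mathcal H_{j+1}$. It has norm at most $b^3$ and rank at most $\beta_{j+1}$, and $\vol f(\Lambda)=R_{j+1}$. The claim follows from \eqref{eq:covol}.

(4) Let $m$ be the number of singular values in $(0,1/b)$, and let $W\subset\im\partial\otimes\R$ be the span of the corresponding singular vectors. Every preimage under $\partial$ of a nonzero $z\in W$ has norm greater than $b\|z\|$. If $Pz=0$, then by \eqref{eq:cycle} the vector $hz$ is a preimage of norm at most $b\|z\|$. Hence $W\cap\ker P=0$, and $m\le k$.

Denote Moore--Penrose inverses by a superscript $+$. If $z\in\im\partial$, then $Pz\in\im A$, so $Pz=AA^+Pz=\partial QA^+Pz$. By \eqref{eq:cycle}, the map
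$$h+QA^+P=\begin{pmatrix}h&Q\end{pmatrix}\begin{pmatrix}1&0\\0&A^+\end{pmatrix}\begin{pmatrix}1\\P\end{pmatrix}$$
is therefore a right inverse of $\partial$ on its image. So $\partial^+$ is this map composed on both sides with orthogonal projections. The two outer factors have norms at most $b^4$ and $b^5$. Every exterior power of the middle factor has norm at most
$$\prod_\sigma\max(1,\sigma^{-1})=\frac{\prod_\sigma\max(1,\sigma)}{\detp A}\le b^{4k},$$
where $\sigma$ runs over the nonzero singular values of $A$, and we used $\detp A\ge1$. Thus $\|\bigwedge^m\partial^+\|\le b^{9m+4k}\le b^{13k}$. The left side is the reciprocal of the product in question.
\end{proof}

We now apply this to the complexes of Theorem \ref{thm:contraction}, suppressing $n$ from the notation. In setting (A) we write $N=[\Gamma:\Gamma_n]$.

\begin{lemma}\label{lem:limits}
Suppose $r\ge2$, in setting {\rm(A)} or {\rm(B)}.
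\begin{enumerate}
\item For $j=0,1$ we have $\log|T_j|=o(v_n)$ and $\log R_j=o(v_n)$.
\item If $\beta_2=o(v_n)$, then $\limsup v_n^{-1}\log R_2\le0$.
\item In setting {\rm(A)}, $\limsup N^{-1}\log\detp\partial_j\le F_j$ for every $j$. For $j=1,2$ the limit exists and equals $F_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large $t$. For large $n$, Lemma \ref{lem:algebra} applies in degrees $0$ and $1$ with $b=e^{Ct}$ and $k=t^{-6/5}v_n$. Here $k\log b=Ct^{-1/5}v_n$. Note also that $R_0\le1$ by \eqref{eq:covol}, and that $\beta_1\le k$. Parts (1) and (2) follow on letting first $n$ and then $t$ tend to infinity.

For (3), let $\mu_n$ be $1/N$ times the counting measure on the eigenvalues of $(\partial_j^{\top}\partial_j)^{1/2}$. Let $\mu$ be the spectral measure of the same operator over $\ell^2\Gamma$, so that $F_j=\int_{(0,\infty)}\log\sigma\,d\mu(\sigma)$. In a Farber sequence each nontrivial element of $\Gamma$ fixes $o(N)$ cosets. So the even moments of $\mu_n$ converge to those of $\mu$. The supports are uniformly bounded, and hence $\mu_n\to\mu$ weakly.

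For $0<a<1$ define a continuous function by $\phi_a(\sigma)=\log\sigma$ for $\sigma\ge a$ and $\phi_a(\sigma)=(\sigma/a)\log a$ for $0\le\sigma\le a$. Then $\phi_a(0)=0$, and $\log\sigma\le\phi_a(\sigma)\le0$ on $(0,a]$. Therefore
$$\limsup\frac{\log\detp\partial_j}{N}\le\int\phi_a\,d\mu\le\int_{[a,\infty)}\log\sigma\,d\mu(\sigma).$$
Letting $a\to0$ gives the standard upper bound. In particular $F_j\ge0$ is finite. For $j=1,2$, take $a=1/b$. Lemma \ref{lem:algebra}(4) gives
$$\liminf\frac{\log\detp\partial_j}{N}\ge\int\phi_a\,d\mu-Ct^{-1/5}\ge F_j-Ct^{-1/5},$$
and we let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
We use setting (A) twice, once for a smooth triangulation of $M$ and once for its dual. Let $\cC$ be the complex of the triangulation.

\smallskip\noindent\textbf{Step 1.}
By \eqref{eq:covol}, $\vol Z_j=R_j\vol(\overline{\im}\,\partial_{j+1})$. So \eqref{eq:gabber} reads
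$$\detp\partial_{j+1}=\vol(Z_{j+1})\vol(Z_j)\,|T_j|/R_j.$$
In the alternating product the covolumes cancel, since $\vol Z_0=1$. This gives the classical identity
\begin{equation}\label{eq:reid}
\sum_j(-1)^j\log|T_j|=\sum_j(-1)^j\log R_j+\sum_j(-1)^{j+1}\log\detp\partial_j.
\end{equation}

\smallskip\noindent\textbf{Step 2.}
The $L^2$-Betti numbers of $M$ vanish, because $G$ has nonzero fundamental rank \cite[Theorem 5.12]{LuckBook}. The group $\Gamma$ is residually finite, so twisting by $L$ multiplies the $L^2$-Betti numbers by $\rank L$ \cite[Theorem 1.1]{BJ}. Weak convergence of the spectral measures of the combinatorial Laplacians now gives $\beta_2=o(N)$, for every coefficient module. Thus all parts of Lemma \ref{lem:limits} apply.

\smallskip\noindent\textbf{Step 3.}
Let $\cC'_j=\Hom(\cC_{5-j},\Z)$, with the dual basis and with boundary maps $\partial'_j=\partial_{6-j}^{\top}$. By Poincar\'e duality this is, up to signs, the based complex of setting (A) for the dual cell decomposition and the module $\Hom(L,\Z)$. Its invariants satisfy
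$$|T'_j|=|T_{4-j}|,\qquad R'_j=1/R_{5-j},\qquad\detp\partial'_j=\detp\partial_{6-j},\qquad F'_j=F_{6-j}.$$
Apply Lemma \ref{lem:limits} to both $\cC$ and $\cC'$, and note that $T_5=0$. We obtain
\begin{align*}
\log|T_j|&=o(N)&&\text{for }j\ne2,\\
\log R_j&=o(N)&&\text{for }j\ne2,3,\\
\log\detp\partial_j&=NF_j+o(N)&&\text{for }j\ne3.
\end{align*}
The first line is the second assertion of the theorem.

\smallskip\noindent\textbf{Step 4.}
Substituting into \eqref{eq:reid} gives
\begin{equation}\label{eq:defect}
\frac{\log|T_2|}{N}=\rho^{(2)}(M;L)+\left(\frac{\log\detp\partial_3}{N}-F_3\right)+\frac{\log R_2}{N}+\frac{\log R'_2}{N}+o(1).
\end{equation}
By Lemma \ref{lem:limits}, each of the three middle terms has upper limit at most zero.
\end{proof}

Since those three terms cannot cancel, the growth rate equals $\rho^{(2)}(M;L)$ if and only if each of them tends to zero.

\medskip

For Theorem \ref{thm:uniform} there is no common base manifold to triangulate, so we replace \eqref{eq:reid} by the Cheeger--M\"uller theorem.

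\begin{proof}[Proof of Theorem \ref{thm:uniform}]
It suffices to consider a sequence $M_n$ with injectivity radius at least $\delta$ and with $v_n$ strictly increasing to infinity. It converges to $X$ by \cite[Theorem 1.5]{7s}, so we are in setting (B).

Let $\Delta_j$ be the Hodge Laplacian on $j$-forms of $M_n$, and put
$$\theta_j(s)=\Tr e^{-s\Delta_j}-\beta_j,\qquad\Theta=\tfrac12\sum_j(-1)^jj\,\theta_j.$$
For any $S\ge1$, the logarithmic analytic torsion is
$$\tau_n=I_S(\Theta)+\int_S^\infty\Theta(s)\frac{ds}s,\qquad I_S(\Theta)=\frac{d}{dz}\bigg|_{z=0}\frac1{\varGamma(z)}\int_0^Ss^{z-1}\Theta(s)\,ds,$$
where $\varGamma$ is Euler's function and the last integral is continued meromorphically. Define $\Theta^X$ in the same way from the pointwise traces $\theta_j^X$ of the heat kernels of $X$. With these signs, $c_{G,\Z}=\lim_{S\to\infty}I_S(\Theta^X)$. Also $\theta^X_j(s)\to0$ as $s\to\infty$, since $X$ has no $L^2$ harmonic forms.

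\smallskip\noindent\textbf{Step 1.}
We recall why $\Delta_1\ge\lambda$ for some $\lambda>0$ independent of $n$. Let $\mathfrak p$ be the complexified isotropy representation of $K$, which is irreducible. If there were no such $\lambda$, Kuga's lemma would give irreducible unitary representations of $G$ which contain $\mathfrak p$ and whose Casimir eigenvalues tend to zero. Take the diagonal matrix coefficient of a unit vector of type $\mathfrak p$ in each. These functions are bounded by $1$, and they are eigenfunctions of a fixed elliptic operator on $G$ with bounded eigenvalues. So a subsequence converges smoothly on compact sets to a positive definite function equal to $1$ at the identity.

The associated unitary representation contains $\mathfrak p$ and has zero Casimir operator, and so the same holds for some irreducible constituent $\pi$. Then $H^1(\mathfrak g,K;\pi)=\Hom_K(\mathfrak p,\pi)\ne0$ by \cite[II, \S3]{BW}. This is impossible, because a nontrivial irreducible unitary representation of a simple group has no cohomology below the real rank \cite[V, \S3]{BW}. In particular $\beta_1=\beta_4=0$.

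\smallskip\noindent\textbf{Step 2.}
For $0<s\le S$, the heat kernel of $X$ at distance $d$ is $O_S(s^{-5/2}e^{-d^2/5s})$ \cite[Lemma 3.8]{BV}. Nontrivial elements of $\Gamma_n$ move each point by at least $2\delta$, and at most $Ce^{Cd}$ of them move it by at most $d$. Summing over $\Gamma_n$ gives
$$\big|\Tr e^{-s\Delta_j}-v_n\theta_j^X(s)\big|=O_S\left(s\int_{M_n}e^{-\inj(x)}dx\right)=s\cdot o(v_n),$$
uniformly for $0<s\le S$. Since $\beta_j\le\Tr e^{-S\Delta_j}$ and $S$ is arbitrary, it follows that $\beta_j=o(v_n)$. Hence
$$I_S(\Theta)=v_nI_S(\Theta^X)+o(v_n).$$

Let $\vartheta_j\ge0$ be the heat trace on coexact $j$-forms. Then $\theta_j=\vartheta_j+\vartheta_{j-1}$ and $\vartheta_j=\vartheta_{4-j}$. So for $s\ge1$, Step 1 gives
$$\Theta(s)=-\tfrac12\sum_j(-1)^j\vartheta_j(s)\le\vartheta_1(s)\le e^{-\lambda(s-1)}\theta_1(1)\le Cv_ne^{-\lambda s}.$$
Letting $n$ and then $S$ tend to infinity, we get $\limsup\tau_n/v_n\le c_{G,\Z}$.

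\smallskip\noindent\textbf{Step 3.}
Give $H_j(M_n;\R)$ the norm dual to the $L^2$ norm on harmonic forms, and let $R_j^{\an}$ be the covolume of the integer classes. Order the orbits of vertices of $Y_n$, and map each simplex to $X$ by geodesic coning in that order. This identifies $H_*(\cC)$ with $H_*(M_n;\Z)$.

The image of a triangle $e$ has bounded area. By the local elliptic estimate, the integral of a harmonic $2$-form $\omega$ over $e$ is at most $C$ times the $L^2$ norm of $\omega$ on the unit neighborhood of $e$. These neighborhoods have bounded overlap. So by the Cauchy--Schwarz inequality, every real $2$-cycle $z$ of $\cC$ satisfies
$$\left|\int_z\omega\right|\le C\|z\|\,\|\omega\|_{L^2(M_n)}.$$
Thus $R_2^{\an}\le C^{\beta_2}R_2$. Since $\beta_2=o(v_n)$, Lemma \ref{lem:limits}(2) gives $\limsup v_n^{-1}\log R_2^{\an}\le0$.

\smallskip\noindent\textbf{Step 4.}
The Cheeger--M\"uller theorem, as stated in \cite[\S2.3]{BV} and rewritten for homology, says that
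$$\sum_j(-1)^j\log|T_j|=\tau_n+\sum_j(-1)^j\log R_j^{\an}.$$
By Poincar\'e duality, $|T_3|=|T_1|$, $T_0=T_4=T_5=0$, and $R^{\an}_{5-j}=1/R_j^{\an}$. Moreover $R_0^{\an}=v_n^{-1/2}$ and $R_1^{\an}=1$. Therefore
$$\log|T_2|=\tau_n+2\log R_2^{\an}+2\log|T_1|-\log v_n.$$
The theorem follows from Steps 2 and 3 and Lemma \ref{lem:limits}(1).
\end{proof}

\bigskip

The rest of the paper proves Theorem \ref{thm:contraction}, so $G$ is again any group with $r\ge2$. Write $G=K\exp(\mathfrak a^+)K$, where $\mathfrak a^+$ is a closed Weyl chamber. For $x=gK$ and $y=g'K$, let $\kappa(x,y)\in\mathfrak a^+$ be the Cartan projection of $g^{-1}g'$. It is Lipschitz in each variable. Let $\eta$ be the sum of the positive roots, counted with multiplicity, and put
$$D(x,y)=\eta(\kappa(x,y)).$$
This is the standard polyhedral metric on $X$. To see that it is a metric, let $m$ be the number of positive roots with multiplicity. Then $e^{D(x,y)}$ is the operator norm of $\bigwedge^m\mathrm{Ad}(g^{-1}g')$, and the singular values of $\mathrm{Ad}(g^{-1}g')$ are symmetric under inversion. The metric $D$ is $G$-invariant and bi-Lipschitz to the Riemannian metric. From now on, distances and balls $B(x,T)$ refer to $D$ unless we say otherwise.

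Let $V$ be the vertex set of $Y_n$. It is uniformly separated and coarsely dense, with constants independent of $n$. Cells have bounded diameter, and each vertex lies in boundedly many of them. Call a pair $(x,y)$ \emph{$w$-regular} if $\alpha(\kappa(x,y))\ge w$ for every simple root $\alpha$. Set
$$\nu(T)=T^{r-1}e^T.$$

\begin{lemma}\label{lem:count}
There is a constant $c_0$ such that the following hold for all $x\in V$, all $w\ge1$, and all sufficiently large $T$.
\begin{enumerate}
\item $c\,\nu(T)\le|V\cap B(x,T)|\le C\nu(T)$.
\item There are at most $C(w/T)\nu(T)$ vertices $y\in B(x,T)$ for which $(x,y)$ is not $w$-regular.
\item If $(x,y)$ is $w$-regular and $D(x,y)\le T$, then
$$|V\cap B(x,T+c_0)\cap B(y,T+c_0)|\ge c\,w\,\nu(T/2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $c_0$ so that every point of $X$ is within $c_0$ of $V$. The number of vertices in a set is at most $C$ times the volume of its unit neighborhood. The number of vertices in its $c_0$-neighborhood is at least $c$ times its volume. So it is enough to estimate volumes.

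In polar coordinates, the volume density at $H\in\mathfrak a^+$ is proportional to $\prod_{\alpha>0}\sinh\alpha(H)$, with roots repeated according to multiplicity \cite[Chapter V]{Knapp}. This is at most $e^{\eta(H)}$, and it is at least $c\,e^{\eta(H)}$ when all simple roots are at least $1$. Use the simple roots as coordinates. The slice $\{\eta=s\}$ of $\mathfrak a^+$ is a simplex with measure proportional to $s^{r-1}$, and the part where some coordinate is at most $w$ has measure $O(ws^{r-2})$. Integrating over $s$ gives (1) and (2).

For (3), let $o$ be the base point of $X$. We may assume $x=o$ and $y=\exp(H)o$, where $H=\kappa(x,y)$. Since $r\ge2$, we can fix a nonzero $J\in\mathfrak a$ with $\eta(J)=0$ and $|\alpha(J)|\le1$ for all simple roots $\alpha$. For integers $i$ with $|i|\le w/2$, both $H/2+iJ$ and $H/2-iJ$ lie in $\mathfrak a^+$. Hence each point $m_i=\exp(H/2+iJ)o$ is a midpoint:
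$$D(x,m_i)=D(m_i,y)=\eta(H)/2\le T/2.$$
There are at least $w/2$ such $i$, and each ball $B_i=B(m_i,T/2)$ lies in $B(x,T)\cap B(y,T)$.

Let $B=B(o,T/2)$. Its indicator function is a $K$-fixed vector in the regular representation of $G$, so by \cite[Theorem 2]{CHH},
$$\vol(B\cap gB)\le\Xi(g)\vol B.$$
Here $\Xi$ is the Harish-Chandra function, which satisfies $\Xi(g)\le C(1+D(o,go))^Ce^{-D(o,go)/2}$ \cite[Chapter VII]{Knapp}. Taking $g=\exp((i-j)J)$, we find that $\vol(B_i\cap B_j)\le Ce^{-c|i-j|}\vol B$. By the Cauchy--Schwarz inequality,
$$\vol\Big(\bigcup_iB_i\Big)\ge\frac{\big(\sum_i\vol B_i\big)^2}{\sum_{i,j}\vol(B_i\cap B_j)}\ge c\,w\vol B\ge c\,w\,\nu(T/2).\qedhere$$
\end{proof}

We also need the usual quadratic filling inequality, with constants that are uniform in $n$.

\begin{lemma}\label{lem:fill}
Two vertices at distance at most $s$, where $s\ge1$, are joined by an edge path of length at most $Cs$. A closed edge path of length $\ell\ge1$ bounds an integer $2$-chain of $\ell^1$-norm at most $C\ell^2$, supported within distance $C\ell$ of the path.
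\end{lemma}

\begin{proof}
First suppose that $s$ and $\ell$ are bounded. In setting (A) the claim then follows from cocompactness. In setting (B), take a Riemannian ball $B$ of bounded radius which contains the covering balls of the vertices in question. The covering balls cut out a convex open cover of $B$. Its nerve is a contractible subcomplex of $Y_n$ containing the given vertices or path. It has boundedly many vertices, so only finitely many complexes can occur, and the claim follows.

In general, we get paths by following a Riemannian geodesic in bounded steps. Given a closed path $u_0,\dots,u_\ell=u_0$, divide the Riemannian geodesic from $u_0$ to $u_i$ into $\ell$ equal parts, and let $u_{i,m}$ be a vertex nearest to the $m$th division point. By convexity of the Riemannian distance, neighbors in this grid are a bounded distance apart. Join them by paths of bounded length. Use the given edges in the row $m=\ell$, and constant paths on the other three sides of the grid. Then fill each of the $\ell^2$ squares by the bounded case.
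\end{proof}

It remains to find a very sparse graph through which all edges of $Y_n$ can be routed. Here is a rough count. Mark vertices with density about $1/\nu(t)$, so that most vertices are within $t$ of a mark. Every edge can then be replaced by a pair of marks at distance at most about $2t$. The density of such pairs is $\nu(2t)/\nu(t)^2$, which is of order $t^{1-r}$. When $r=2$ this just fails to be $o(1/t)$. However, by Lemma \ref{lem:count}(3), most pairs of marks are the base of many triangles. So we can discard most pairs at random, and recover each of them from the other two sides of a surviving triangle. The next lemma carries this out.

\begin{lemma}\label{lem:graph}
For every sufficiently large $t$ and all $n\ge n_0(t)$, there are a $\Gamma_n$-equivariant map $\pi:V\to V$ and a $\Gamma_n$-invariant set $E\subset V\times V$ with the following properties.
\begin{enumerate}
\item $D(u,\pi u)\le t$ for all $u\in V$, and $D(x,y)\le3t$ for all $(x,y)\in E$.
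\item For every oriented edge of $Y_n$, from $u$ to $u'$, there is a directed path of at most two pairs in $E$ from $\pi u$ to $\pi u'$.
\item The sets $\pi(V)$ and $E$ each consist of at most $C(\log t)^4t^{-5/4}v_n$ orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_1$ bound the distance between adjacent vertices, and put
$$T=2t+c_1,\qquad p=\frac{(\log t)^2}{\nu(t)},\qquad q=t^{-1/4},\qquad w=t^{3/4}.$$
Take $t$ large enough that $T+c_0\le3t$. Since $r\ge2$,
\begin{equation}\label{eq:pairs}
p^2\nu(T+c_0)\le C(\log t)^4/t.
\end{equation}
\emph{Mark} each $\Gamma_n$-orbit of vertices with probability $p$. \emph{Select} each orbit of ordered pairs of vertices at distance at most $T+c_0$ with probability $q$. All these choices are independent.

Call $u\in V$ \emph{missed} if $B(u,t)$ contains no marked vertex. In that case set $\pi u=u$. Otherwise let $\pi u$ be a marked vertex in $B(u,t)$. The action is free, so this can be done equivariantly. Let $E=E_0\cup E_1\cup E_2$, where:
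\begin{itemize}
\item $E_0$ consists of the pairs $(\pi u,\pi u')$ for which $u,u'$ are adjacent and at least one of them is missed;
\item $E_1$ consists of the selected pairs of distinct marked vertices;
\item $E_2$ consists of the pairs $(x,y)$ of distinct marked vertices with $D(x,y)\le T$ for which there is no $z$ with $(x,z),(z,y)\in E_1$.
\end{itemize}
Properties (1) and (2) hold for every outcome. For (3) we bound expectations.

Call $x$ \emph{good} if $B(x,3t)$ embeds in $M_n$. There are at most $Cv_n$ orbits of vertices. Since $M_n$ converges to $X$ and its injectivity radius is bounded below, only $o(v_n)$ of them are not good. Here $t$ is fixed, so these vertices, and the pairs of length at most $3t$ that begin at them, contribute $o(v_n)$ to each count. From now on we count only at good vertices.

A good vertex is missed with probability at most $\exp(-c(\log t)^2)\le t^{-2}$, by Lemma \ref{lem:count}(1). Every vertex of $\pi(V)$ is marked or missed, and $p\le t^{-2}$. So the expected numbers of orbits in $\pi(V)$ and in $E_0$ are at most $Ct^{-2}v_n+o(v_n)$.

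Let $x$ be good. By \eqref{eq:pairs}, the expected number of pairs $(x,y)\in E_1$ is at most
$$Cq\,p^2\nu(T+c_0)\le C(\log t)^4t^{-5/4}.$$
By Lemma \ref{lem:count}(2), the expected number of pairs $(x,y)\in E_2$ which are not $w$-regular is at most
$$C(w/T)\,p^2\nu(T)\le C(\log t)^4t^{-5/4}.$$

Finally, let $(x,y)$ be $w$-regular with $D(x,y)\le T$. By Lemma \ref{lem:count}(3), at least $c\,w\,\nu(t)$ vertices $z\ne x,y$ lie within $T+c_0$ of both $x$ and $y$. For each of them, consider the event that $z$ is marked and that both $(x,z)$ and $(z,y)$ are selected. Since $x$ is good, the vertices $x$, $y$ and all the $z$ lie in distinct orbits. The same is then true of all the pairs $(x,z)$ and $(z,y)$. So each event has probability $pq^2$, and the events are independent of each other and of the marks at $x$ and $y$. Therefore
$$\mathbb P\big((x,y)\in E_2\big)\le p^2(1-pq^2)^{c\,w\,\nu(t)}\le p^2\exp(-c\,t^{1/4}).$$
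By \eqref{eq:pairs}, the sum of this over $y$ is at most $t^{-2}$ for large $t$.

The expected total number of orbits in $\pi(V)$ and $E$ is thus at most $C(\log t)^4t^{-5/4}v_n+o(v_n)$. Some outcome does at least as well as the expectation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contraction}]
Take $\pi$ and $E$ from Lemma \ref{lem:graph}. For each ordered pair of vertices $x,y$ at distance at most $3t$, choose an edge path $[x,y]$ from $x$ to $y$ of length at most $Ct$, and regard it as a $1$-chain. We make this choice and all later ones $\Gamma_n$-equivariantly.

For a vertex $u$, define $h_0(u)=[\pi u,u]$. Then $(1-\partial h_0)u=\pi u$. For an edge $e$ from $u$ to $u'$, let $P(e)$ be the sum of the chains $[x,y]$ along a path of at most two pairs $(x,y)\in E$ from $\pi u$ to $\pi u'$. The chain
$$e-h_0\partial e-P(e)=[\pi u,u]+e-[\pi u',u']-P(e)$$
is a closed edge path of length at most $Ct$. Let $h_1(e)$ be a filling given by Lemma \ref{lem:fill}. Then $1-\partial h_1-h_0\partial=P$.

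Now tensor these maps with the identity of $L$ and pass to $\Gamma_n$-coinvariants. The image of $1-\partial h_0$ is spanned by elements $x\otimes\ell$, with one $x$ from each orbit in $\pi(V)$. The image of $P$ lies in the span of elements $[x,y]\otimes\ell$, with one $(x,y)$ from each orbit in $E$. So both ranks are at most $C(\rank L)(\log t)^4t^{-5/4}v_n$, which is at most $t^{-6/5}v_n$ for large $t$.

It remains to bound the norms. Each of $h_0$ and $h_1$ sends a cell of $Y_n$ to a chain of $\ell^1$-norm at most $Ct^2$, supported within distance $Ct$ of that cell. At most $e^{Ct}$ cells lie within this distance of a given cell. So each row and each column of the resulting matrices has at most $e^{Ct}$ nonzero entries. In setting (B), the entries have absolute value at most $Ct^2$. In setting (A), suppose that a cell $g'e'$ occurs in the image of $ge$. Then $g'^{-1}g$ has word length at most $Ct$ in $\Gamma$, so it acts on $L$ by a matrix with entries bounded by $e^{Ct}$. This is the matrix which expresses the vectors $g\ell$ in terms of the vectors $g'\ell$. In both settings, then, all absolute row sums and column sums are at most $e^{Ct}$, after increasing $C$. The same bound follows for the operator norms.
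\end{proof}

\end{document}
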